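\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\CD}{{\sf CD}}
\newcommand{\Ch}{{\sf Ch}}
\newcommand{\U}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}

\title[Extended RCD spaces that are not Ricci limits]
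{Extended Metric Measure Spaces with Synthetic Ricci Lower Bounds That Are Not Ricci Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct an extended metric measure space that satisfies $\RCD(-1,\infty)$ and is
not a limit of Riemannian manifolds with $\Ric\ge-1-o(1)$, whatever their dimensions.
For some $\e>0$ it is not even a limit of $\RCD(-1-\e,\infty)$ metric measure spaces,
in the sense of inverse limits, of Gromov's pyramids, or of the two-time distributions
of Brownian motion. The space is a compact lamination by smooth weighted manifolds.
The obstruction is the failure of the Connes embedding conjecture.
\end{abstract}
\maketitle

\section{Introduction}
\paragraph{\bf Ricci limits and synthetic bounds}
By an mm-space we mean a complete separable metric space with a fully supported Borel
probability measure. The condition $\RCD(K,\infty)$ holds on closed Riemannian manifolds
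with $\Ric\ge K$, and it passes to limits \cite{AGSD,GMS,OY}. A basic question is whether
it characterises these limits. The condition involves no dimension, so the approximating
manifolds must be allowed unbounded dimension. Their limits then include spaces such as
the Wiener space, whose distance takes the value $+\infty$. These are Polish extended
mm-spaces in the sense of \cite{AGSC}.

Suzuki and Yokota \cite{SY} proved that every Polish extended mm-space is an inverse limit
of mm-spaces, and that inverse limits of $\RCD(K,\infty)$ mm-spaces are $\RCD(K,\infty)$.
One would like to combine the two statements: can every $\RCD(K,\infty)$ extended space be
approximated by mm-spaces with the same curvature bound? The question also arises in
Gromov's compactification of the space of mm-spaces by pyramids \cite{Gr,Sh}, every point
of which is represented by an extended space, by Gigli, Suzuki and Vincini \cite{GSV}.
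We show that the answer is negative for $K<0$.

\smallskip
\paragraph{\bf Three notions of approximation}
Let $(Y,d,\mu)$ be a Polish extended mm-space and let $(X_n,d_n,\mu_n)$ be mm-spaces, with
heat semigroups $P_t$ and $P^n_t$. We consider the following senses in which $X_n$ may
approximate $Y$.
\begin{enumerate}
\item[(I)] \emph{Inverse limit.} The $X_n$ form an inverse system and
$Y\cong\varprojlim X_n$ in the sense of \cite{SY}.
\item[(W)] \emph{Weak convergence of pyramids.} For every $k$, the set of joint laws of
$k$ Borel $1$-Lipschitz functions $X_n\to[-k,k]$ converges to the corresponding set for
$Y$, in the Hausdorff distance of the Prokhorov metric (see \cite[Chapter~6]{Sh}).
\item[(B)] \emph{Approximation of Brownian motion.} For every finite Borel partition
$(A_i)$ of $Y$ there are Borel partitions $(A_i^n)$ of $X_n$ such that
\[
\int_{A_i^n}P_t^n\1_{A_j^n}\,d\mu_n\longrightarrow\int_{A_i}P_t\1_{A_j}\,d\mu
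\qquad\text{for all $i,j$ and $t>0$.}
\]
\end{enumerate}
Notion (W) extends measured Gromov--Hausdorff convergence and concentration.
Notion (B) is one-sided: the $X_n$ may contain any amount of structure that $Y$ does
not see.

\smallskip
\paragraph{\bf Main results}
\begin{thm}\label{t:main}
There are $\e>0$, $N<\infty$ and a compact weighted Riemannian lamination $Y$ with the
following properties.
\begin{enumerate}
\item The leaves have $N$-Bakry--\'Emery Ricci curvature at least $-1$, and $Y$ is a
Polish extended mm-space satisfying $\RCD(-1,\infty)$.
\item No sequence of $\RCD(-1-\e,\infty)$ mm-spaces approximates $Y$ in any of the senses
{\rm(I)}, {\rm(W)}, {\rm(B)}.
\end{enumerate}
\end{thm}
Thus, for each $K<0$, the closure in Gromov's compactification of the closed manifolds of
all dimensions with $\Ric\ge K$ omits some $\RCD(K,\infty)$ spaces. The obstruction can be
detected by finitely many numbers.

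\begin{thm}\label{t:finite}
One can choose $Y$ and $\e$ in Theorem~\ref{t:main}, a finite Borel partition $(A_i)$ of
$Y$ and times $t_1,\dots,t_k>0$ such that
\[
\max_{i,j,l}\Bigl|\int_{A_i'}P^X_{t_l}\1_{A_j'}\,d\mu_X
-\int_{A_i}P_{t_l}\1_{A_j}\,d\mu\Bigr|\ge\e
\]
for every $\RCD(-1-\e,\infty)$ mm-space $X$ and every Borel partition $(A_i')$ of $X$.
\end{thm}
This is a dimension-free inequality for the heat semigroups of all closed manifolds with
$\Ric\ge-1$. It is not a consequence of the Bakry--\'Emery inequality
$\Gamma_2\ge-\Gamma$ for general diffusions, because $Y$ satisfies that inequality.

\smallskip
\paragraph{\bf The obstruction}
The heat kernel of an $\RCD$ mm-space has a density, so its square root is a
Hilbert--Schmidt operator. Suppose that $Y$ has a flat region on which the curvature bound
is an equality. Then the reverse Poincar\'e inequality on an approximating space is almost
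an equality there. This makes a rescaled square root of the heat kernel almost commute
with translations, however large the hidden part of the space may be. We deduce that the
holonomy of the region has approximate matrix models (Theorem~\ref{t:matrix}). We then
build $Y$ around an equivalence relation that has none.

\smallskip
\paragraph{\bf Earlier work}
The cone over $\R P^2$ is an $\RCD(0,3)$ space that is not a non-collapsed Ricci limit
\cite{Si}, but that obstruction fixes the dimension of the approximating manifolds. We know
of no earlier obstruction valid in all dimensions. Bowen, Chapman, Lubotzky and Vidick
\cite{BCLV,BCV} disproved the Aldous--Lyons conjecture, the analogous approximation
problem for graphs of bounded degree. Building on their work and on \cite{JNVWY}, Manzoor
\cite{Ma} found an equivalence relation whose von Neumann algebra is not Connes embeddable.
We use his theorem as a black box.

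The passage from almost central Hilbert--Schmidt operators to matrices goes back to Connes
\cite{Co}. Our use of near equality in a curvature inequality is in the spirit of Cheeger
and Colding \cite{CC}. The gluing in Section~\ref{s:ex} combines a time change, as in
\cite{HS}, with a logarithmic cut-off, as in \cite{BH}. Related conformal modifications
appear in \cite{HNW}. Comparisons of Cheeger energies like those in Section~\ref{s:gen}
appear in \cite{OY,GSV}.

\smallskip
\paragraph{\bf Scope}
The space $Y$ is an extended space, and we do not decide whether every $\RCD$ mm-space is a
Ricci limit. The proof says nothing about $K\ge0$, or about approximations whose curvature
bound is much worse than that of $Y$.

\smallskip
\paragraph{\bf Organisation}
Section~\ref{s:lam} treats laminations and collects the results we quote.
Section~\ref{s:mat} constructs the matrix models from a local convergence of generators.
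Section~\ref{s:gen} derives this convergence from (I), (B) and (W).
Section~\ref{s:ex} constructs $Y$ and proves Theorems~\ref{t:main} and~\ref{t:finite}.

\section{Laminations and extended metric measure spaces}\label{s:lam}
We write $\Ch(f)=\int|\nabla f|^2d\mu$ for the Cheeger energy, $\Gamma$ for the carr\'e du
champ, and $P_t=e^{t\Delta}$.

\subsection{Laminations}
\begin{defn}
A \emph{box} is a product $B\times T$ of an open ball $B\subset\R^D$ and a compact, totally
disconnected, metrisable space $T$, called its transversal. A \emph{lamination} is a compact
metrisable space covered by finitely many open boxes whose changes of coordinates are
locally of the form $(x,z)\mapsto(\psi(x),\theta(z))$ with $\psi$ smooth. We require the
transversals to carry finite, atomless, fully supported measures $m$ preserved by the maps
$\theta$. The \emph{plaques} $B\times\{z\}$ join up to form \emph{leaves}.

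A function or tensor is \emph{smooth} if it is smooth in $x$ and locally independent
of~$z$. A \emph{weighted Riemannian lamination} has a smooth leafwise metric $g$ and a
smooth function $V$. It carries the probability measure $\mu$ proportional to
$e^{-V}\mathrm{vol}_g\otimes m$ and the leafwise distance $d$, which is infinite between
different leaves.
\end{defn}

Given countably many Borel subsets of the transversals, and measure-preserving Borel
bijections between them, we may assume that the sets are clopen and the maps continuous.
For this, replace each transversal by the Stone space of a countable subalgebra of its
measure algebra. Choose the subalgebras to contain the clopen sets and the given sets, and
to be stable under the maps $\theta$ and the given maps. This \emph{refinement} is an
isomorphism in the sense of \cite{SY}, and it does not affect (I), (W) or (B).

\begin{prop}\label{p:rcd}
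A weighted Riemannian lamination $Y$ is a Polish extended mm-space. Its Cheeger energy is
the leafwise Dirichlet integral, and $\Delta=\Delta_g-\nabla V\cdot\nabla$ on smooth
functions. If $\Ric+\Hess V\ge Kg$, then $Y$ satisfies $\RCD(K,\infty)$.
\end{prop}
\begin{proof}
The leaves are complete, and $d$ is lower semicontinuous by the Arzel\`a--Ascoli theorem.
By Rademacher's theorem on plaques, the slope of a Borel Lipschitz function equals the norm
of its leafwise gradient almost everywhere. The leafwise Dirichlet integral is a closed
quadratic form. Smooth functions are dense in its domain, by mollification in boxes. Hence
it is the Cheeger energy.

It remains to prove $\CD(K,\infty)$. Let $\nu_i=\rho_i\mu$, $i=0,1$, have finite entropy
and finite distance $W_2$. An optimal coupling is concentrated on a $d^2$-cyclically
monotone set \cite[Theorem~6.1.4]{AGSG}. Lift it to a measure $\Pi$ on minimising
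geodesics, and let $\nu_t$ be the law of $\gamma_t$. Then $(\nu_t)$ is a $W_2$-geodesic.

Choose a transversal $T$ meeting every leaf and a Borel retraction $p:Y\to T$ along leaves.
Disintegrate $\Pi=\int\Pi_z\,dm(z)$ with respect to $p(\gamma_0)$. For a leaf $L$ put
$\Pi^L=\sum_{z\in L\cap T}\Pi_z$, and let $\nu_t^L$ be its marginal at time $t$. Since $m$
is invariant under the leaf relation on $T$,
\[
\nu_t=\int_T\nu_t^{L(z)}\big|_{p^{-1}(z)}\,dm(z).
\]
The same formula relates $\mu$ to the weighted volumes $\mu^L$. So $\nu_i^L=\rho_i\mu^L$
for $i=0,1$ and almost every $L$.

Restrict $\Pi^L$ to geodesics with both ends in a ball of radius $R$ in $L$. The restriction
is finite and cyclically monotone, hence optimal. By the Jacobian estimate on weighted
manifolds \cite{CMS}, its marginal at time $t$ has a density $\rho_t^R$ such that
\[
\rho_t^R(\gamma_t)\le\rho_0(\gamma_0)^{1-t}\rho_1(\gamma_1)^t
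e^{-Kt(1-t)d(\gamma_0,\gamma_1)^2/2}
\]
almost surely. As $R\to\infty$, the functions $\rho_t^R$ increase to the density of
$\nu_t$. Taking logarithms and integrating against $\Pi$ gives the entropy inequality.
\end{proof}

\subsection{The heat flow on metric measure spaces}
An $\RCD(K,\infty)$ mm-space is a length space. It has the following properties for $t>0$;
see \cite{AGSD,AGSB,AGMR} for (F1)--(F3) and \cite[Section~3.3]{Gi} for (F4).
\begin{enumerate}
\item[(F1)] $P_t$ has a symmetric density $p_t(x,x')$ with respect to $\mu$, and
$\sqrt{p_t(\cdot,x')}\in W^{1,2}$ for every $x'$.
\item[(F2)] If $f$ is bounded and Lipschitz, the slope of $P_tf$ is everywhere at most
$e^{-Kt}(P_t\Gamma(f))^{1/2}$.
\item[(F3)] If $f$ is bounded, then
$\Gamma(P_tf)\le c_K(t)\bigl(P_tf^2-(P_tf)^2\bigr)$ and
$\Lip(P_tf)^2\le c_K(t)\|f\|_\infty^2$, where $c_K(t)=K/(e^{2Kt}-1)$.
\item[(F4)] If $f\in D(\Delta)$ is Lipschitz, then $\Gamma(f)\in W^{1,2}$ and
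\[
\Ch(\Gamma(f))\le4\Lip(f)^2\bigl(\|\Delta f\|_2^2-K\Ch(f)\bigr).
\]
\end{enumerate}
Property (F1) is the one that fails on laminations.

\subsection{A finite obstruction to matrix models}
A tracial von Neumann algebra is \emph{embeddable} if it has a trace-preserving embedding
into a tracial ultraproduct of matrix algebras. We use two results.

\begin{thm}[Manzoor \cite{Ma}]\label{t:Ma}
There is a countable probability-measure-preserving Borel equivalence relation $R$ whose
von Neumann algebra $L(R)$ is not embeddable.
\end{thm}

\begin{thm}[{\cite[Theorem~6.2.7]{BO}}]\label{t:BO}
Let $\mathcal A\subset B(H)$ be a separable unital $C^*$-algebra. Let $\tau$ be a state on
$B(H)$ with $\tau(aT)=\tau(Ta)$ for all $a\in\mathcal A$ and $T\in B(H)$. Then the von
Neumann algebra generated by $\mathcal A$ in the GNS representation of $\tau|_{\mathcal A}$
is embeddable.
\end{thm}

A \emph{test} consists of the following data: a compact, totally disconnected, metrisable
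space $Z$ with an atomless, fully supported probability measure $m$; an action of a finitely
generated free group $\mathbb F$ by measure-preserving homeomorphisms; and finitely many
pairs $(r_j,C_j)$, where $r_j\in\mathbb F$ fixes the clopen set $C_j$ pointwise.

A \emph{model over} a Borel set $Z'\subset Z$ is an embeddable algebra containing
$L^\infty(Z,m)$, with the trace extending $m$, together with a unitary representation $v$ of
$\mathbb F$ in it such that
\[
v_s\1_Av_s^*=\1_{sA},\qquad v_{r_j}\1_{C_j\cap Z'}=\1_{C_j\cap Z'}
\]
for every generator $s$, every Borel set $A\subset Z'$ and every $j$.

\begin{lem}\label{l:test}
There are a test and $\eta>0$ for which there is no model over any set of measure at least
$1-\eta$.
\end{lem}
\begin{proof}
Take $R$ from Theorem~\ref{t:Ma}. After taking its product with a trivial relation, we may
assume that the measure is atomless. By \cite{FM}, $R$ is generated by an action of a free
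group of countable rank. Pass to a Stone space $Z$ in which the fixed set $C_w$ of each word
$w$ is clopen up to a null set. Then $w$ fixes this clopen set pointwise. The first $k$ words,
with their sets $C_w$, define a test.

Suppose that, for every $k$, this test has a model over a set of measure at least $1-1/k$.
In the ultraproduct of these models we have $v_w\1_Av_w^*=\1_{wA}$ and
$v_w\1_{C_w}=\1_{C_w}$ for all $w$ and $A$. Up to a null set, $Z\setminus C_w$ is a countable
disjoint union of sets $A'$ with $wA'\cap A'=\emptyset$, and $\tau(v_w\1_{A'})=0$ for such
sets. Hence $\tau(v_w\1_A)=m(A\cap C_w)$. These are the moments of the generators of $L(R)$.
So $L(R)$ is embeddable, a contradiction.
\end{proof}

\section{Matrix models for Ricci limits}\label{s:mat}
Fix $K<0$ and a non-principal ultrafilter $\omega$. Let $Y$ be a weighted Riemannian
lamination, and let $X_n$ be $\RCD(K_n,\infty)$ mm-spaces with $K_n\to K$.

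\begin{defn}\label{d:gen}
An open set $\U\subset Y$ is \emph{$K$-Gaussian} if there is a smooth map $u:\U\to\R^D$ that
is a local isometry on leaves and for which $V-K|u|^2/2$ is constant.

Borel maps $F_n:X_n\to Y$ \emph{approximate the generator on} an open set $\U$ if
$(F_n)_*\mu_n\to\mu$ weakly and, for every $f\in C_c^\infty(\U)$,
\begin{equation}\label{e:gen}
\lim_\omega\|f_n-f\circ F_n\|_2=0,\qquad\text{where }
f_n:=(1-\Delta_n)^{-1}\bigl((f-\Delta f)\circ F_n\bigr).
\end{equation}
\end{defn}
On a $K$-Gaussian set, $\Delta=\sum_i(\partial_i^2-Ku_i\partial_i)$ in the coordinates $u$,
and $\Ric+\Hess V=Kg$.

Let $Z\subset\U$ be a compact transversal, that is, a finite disjoint union of sets
$\{x\}\times T$ in boxes. For finitely many indices $s$, let $A_s\subset Z$ be clopen. Suppose
that we are given a continuous family of leafwise paths in $\U$ from $z\in A_s$ to
$\theta_s(z)\in Z$, with $\theta_s$ injective. A \emph{relation} is a word in the
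$\theta_s^{\pm1}$, together with a clopen set $C$ on which it is defined, such that for each
$z\in C$ the concatenated path is a loop that is null-homotopic in its leaf of $\U$.

\begin{thm}\label{t:matrix}
Suppose that $\U$ is $K$-Gaussian and that $F_n$ approximate the generator on $\U$. Fix
finitely many relations. Then there is an embeddable algebra containing $L^\infty(Z,m)$, with
trace proportional to $m$, and containing partial isometries $v_s$ such that
\[
v_s^*v_s=\1_{A_s},\qquad v_s\1_Av_s^*=\1_{\theta_sA}\quad(A\subset A_s).
\]
For each of the given relations, the corresponding word $v$ in the $v_s$ and $v_s^*$ satisfies
$v\1_C=\1_C$.
\end{thm}

The proof takes up the rest of the section. We first let $n\to\infty$ along $\omega$ and then
let $t\downarrow0$. The symbol $O(t^\infty)$ means $O(t^N)$ for every $N$.

\subsection{Almost equality in the reverse Poincar\'e inequality}
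The map $f\mapsto f_n$ is linear. By (F3), the functions $f_n$, $|\nabla f_n|$ and
$\Delta_nf_n$ are bounded by $C\|f\|_{C^2}$, uniformly in $n$.

\begin{lem}\label{l:calc}
Let $f,k\in C_c^\infty(\U)$. Then $\Delta_nf_n-(\Delta f)\circ F_n$ and
$\Gamma(f_n,k_n)-\Gamma(f,k)\circ F_n$ tend to $0$ in $L^2$ along $\omega$. Moreover,
\begin{equation}\label{e:taylor}
\lim_\omega\Bigl\|P^n_tf_n-\sum_{j<N}\frac{t^j}{j!}(\Delta^jf)\circ F_n\Bigr\|_2
\le\frac{t^N}{N!}\|\Delta^Nf\|_2 .
\end{equation}
\end{lem}
\begin{proof}
The first claim is \eqref{e:gen}. Iterating it in
$P^n_tf_n=f_n+\int_0^tP^n_r\Delta_nf_n\,dr$ gives \eqref{e:taylor}.

For $\Gamma$, we may assume $k=f$ by polarisation. The functions $a_n=f_n^2-(f^2)_n$ tend to
$0$ in $L^2$ and have bounded Laplacians, so $\Ch(a_n)\to0$. The functions
$e_n=\Gamma(f_n)-(\Gamma(f))_n$ are bounded in $W^{1,2}$ by (F4), and
$2e_n-\Delta_na_n\to0$ in $L^2$. Therefore
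$2\|e_n\|_2^2=-\int\Gamma(e_n,a_n)\,d\mu_n+o(1)\to0$.
\end{proof}

Fix an open set $\U_0$ with compact closure in $\U$, to be specified later. Multiply $u$ by a
cut-off in $C_c^\infty(\U)$ equal to $1$ on $\U_0$. We keep the name $u$ and write
$u_n=(u_{n,i})_{i\le D}$ for its approximation \eqref{e:gen}. The estimates below are uniform
for $f$ in a bounded subset of $C_c^\infty(\U_0)$.

On $\R^D$, the operator $\sum_i(\partial_i^2-Ky_i\partial_i)$ has the Gaussian transition
density $Q_t(y,\cdot)$ with mean $e^{-Kt}y$ and covariance $\sigma_t^2I$, where
$\sigma_t^2=(1-e^{-2Kt})/K$. Put
\[
\lambda_t=e^{-Kt}/\sigma_t^2,\qquad
S_i(y,y')=\partial_{y_i}\log Q_t(y,y')=\lambda_t(y_i'-e^{-Kt}y_i).
\]
Then $\lambda_t^2\sigma_t^2=\lambda_te^{-Kt}=c_K(t)$. The Taylor series in \eqref{e:taylor} is
local. Hence, for every polynomial $q$,
\begin{equation}\label{e:poly}
\lim_\omega\bigl\|f_n\bigl(P^n_t(q(u_n))-(Q_tq)(u_n)\bigr)\bigr\|_2=O(t^\infty).
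\end{equation}

Let $\varrho(x,x')=\sqrt{p_t^n(x,x')}$. Using (F1), define $R_i$ by
\[
2\,\Gamma\bigl(u_{n,i},\varrho(\cdot,x')\bigr)(x)=R_i(x,x')\varrho(x,x'),
\]
with $R_i=0$ where $\varrho=0$.

\begin{lem}\label{l:score}
We have
\[
\lim_\omega\iint f_n(x)^2\bigl(R_i(x,x')-S_i(u_n(x),u_n(x'))\bigr)^2
p^n_t(x,x')\,d\mu_nd\mu_n=O(t^\infty).
\]
\end{lem}
\begin{proof}
Let $k$ be bounded and supported on a set of points $x'$ where $\Ch(\varrho(\cdot,x'))$ is
bounded. Differentiation under the integral gives
\begin{equation}\label{e:rep}
\Gamma(u_{n,i},P^n_tk)(x)=\int k(x')R_i(x,x')p^n_t(x,x')\,d\mu_n(x').
\end{equation}
Apply (F3) to a countable dense family of such $k$. This yields
$\int R_i^2p^n_t\,d\mu_n(x')\le c_{K_n}(t)\Gamma(u_{n,i})(x)$ for almost every $x$. It follows
that \eqref{e:rep} holds for all bounded $k$, including $k=1$.

Expanding the square, the integral in $x'$ in the statement, without the factor $f_n^2$, is at
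most
\[
c_{K_n}(t)\Gamma(u_{n,i})-2\lambda_t\Gamma(u_{n,i},P^n_tu_{n,i})
+\lambda_t^2\bigl(P^n_tu_{n,i}^2-2e^{-Kt}u_{n,i}P^n_tu_{n,i}+e^{-2Kt}u_{n,i}^2\bigr).
\]
Multiply by $f_n^2$ and integrate, integrating the middle term by parts. By
Lemma~\ref{l:calc} and \eqref{e:poly}, the limit is
\[
\bigl(c_K(t)-2\lambda_te^{-Kt}+\lambda_t^2\sigma_t^2\bigr)\int f^2d\mu+O(t^\infty).
\]
The bracket vanishes.
\end{proof}

\subsection{An almost central operator}
Put $h=\sqrt t$ and $q_t(y,y')=e^{-K|y|^2/2}Q_t(y,y')$, which is symmetric. Fix an even real
function $\psi\in C_c^\infty(\R^D)$ with $\int\psi^2=1$. For $|b|\le2h$ define
\[
M_b(y,y')=\frac{h^{-D/2}\,\psi\bigl((y-y'-b)/h\bigr)}{q_t(y,y')^{1/2}},\qquad
\xi_b(x,x')=M_b\bigl(u_n(x),u_n(x')\bigr)\varrho(x,x').
\]
For $y,y'$ in a bounded set and $|y-y'|\le Ch$, the function $q_t$ is comparable to $h^{-D}$.
So $|\xi_b|\le C\varrho$, uniformly in $n$ and $t\le1$. We regard $\xi_b$ as a
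Hilbert--Schmidt operator on $L^2(X_n)$. Then $\xi_b^*=\xi_{-b}$. Put $\xi=\xi_0$.

A bounded function $f$ on $Y$ acts by multiplication by $f\circ F_n$, and
\begin{equation}\label{e:dom}
\|f\xi_b\|_{\HS}\le C\|f\circ F_n\|_2 .
\end{equation}

The operator $D_i=\Gamma(u_{n,i},\cdot)+\frac12\Delta_nu_{n,i}$ is skew-symmetric on
$W^{1,2}(X_n)$. The operator $D_i\oplus(-D_i)$ has equal deficiency indices. We fix a
skew-adjoint extension of it on $H_n=L^2(X_n)\oplus L^2(X_n)$, again called $D_i$. All other
operators are extended by zero to the second summand.

A \emph{step} is a vector $a=re_i$. It defines the unitary $U(a)=e^{-rD_i}$. We write $f^a$
for the function $f$ translated by $a$ along the leaves, in the coordinates $u$. Finally,
$T\approx T'$ means $\lim_\omega\|T-T'\|_{\HS}=O(t^\infty)$.

\begin{lem}\label{l:move}
If $a$ is a step and $|a|,|b|\le h$, then
\begin{equation}\label{e:move}
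U(a)f\xi_b\approx f^a\xi_{a+b},\qquad U(a)f\xi\approx f^a\xi\,U(a).
\end{equation}
\end{lem}
\begin{proof}
Let $k=f^{re_i}$ and $\zeta_r(x,x')=k_n(x)\,\xi_{b+re_i}(x,x')$. For each $x'$, this is a $C^1$
curve in $W^{1,2}(X_n)$. Since $\partial_{y_i}\log q_t=S_i-Ky_i$,
\[
(\partial_r+\partial_{y_i})M_{b+re_i}=-\tfrac12(S_i-Ky_i)M_{b+re_i}.
\]
On $\U_0$ we have $\Gamma(u_i,u_j)=\delta_{ij}$, $\Delta u_i=-Ku_i$ and
$\partial_rk=-\Gamma(u_i,k)$. The chain rule and Lemma~\ref{l:calc} therefore give
\[
\partial_r\zeta_r+D_i\zeta_r=\tfrac12k_n\,(R_i-S_i)\,\xi_{b+re_i}+o(1).
\]
Here $o(1)$ tends to zero in $L^2(\mu_n\otimes\mu_n)$ along $\omega$. It does so uniformly in
$r$, by equicontinuity. By Lemma~\ref{l:score}, the remaining term is $O(t^\infty)$. Integrating
$\frac d{dr}(e^{rD_i}\zeta_r)$ proves the first relation, in view of \eqref{e:gen} and
\eqref{e:dom}.

Choose $\kappa\in C_c^\infty(\U_0)$ equal to $1$ on a fixed neighbourhood of $\supp f$. For small
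$t$, the functions $(1-\kappa)^2$ and $(1-\kappa^{-a})^2$ vanish near $\supp f^a$. Thus
\eqref{e:taylor} gives
\[
f^a\xi\kappa\approx f^a\xi,\qquad f^a\xi_a\kappa^{-a}\approx f^a\xi_a .
\]
The adjoint of $U(-a)\kappa\xi\approx\kappa^{-a}\xi_{-a}$ is
$\xi\kappa U(a)\approx\xi_a\kappa^{-a}$. Hence
\[
f^a\xi U(a)\approx f^a\xi\kappa U(a)\approx f^a\xi_a\kappa^{-a}\approx f^a\xi_a
\approx U(a)f\xi.\qedhere
\]
\end{proof}

A sequence of steps $w=(a_1,\dots,a_l)$ is \emph{admissible} for $f$ if the polygonal path with
these steps can be followed inside $\U_0$ from every point of $\supp f$. Put
$U_w=U(a_l)\cdots U(a_1)$, and let $f^w$ be the transported function.

\begin{lem}\label{l:word}
Let $w$ be admissible for $f$ and independent of $t$. Then
\begin{equation}\label{e:central}
U_wf\xi\approx f^w\xi\,U_w .
\end{equation}
Suppose that $w'$ is obtained by exchanging two consecutive non-parallel steps of $w$, and that
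the rectangle they span also lifts to $\U_0$ for every starting point in $\supp f$. Then
$U_wf\xi\approx U_{w'}f\xi$.
\end{lem}
\begin{proof}
Subdivide $w$ into $O(h^{-1})$ steps of length at most $h$. Then \eqref{e:move} gives
\eqref{e:central}. The exchange is a succession of $O(h^{-2})$ exchanges of steps $a,a'$ of
length at most $h$. If these two steps are preceded by $w_0$, then
\[
U(a')U(a)U_{w_0}f\xi\approx U(a')U(a)f^{w_0}\xi\,U_{w_0}
\approx(f^{w_0})^{a+a'}\xi_{a+a'}U_{w_0}.
\]
The right side is symmetric in $a$ and $a'$. The later steps are unitaries acting on the left,
so they do not increase the error. Altogether we add $O(h^{-3})$ errors of size $O(t^\infty)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:matrix}}
Split the sets $A_s$ into clopen pieces. On each piece, the given paths are homotopic in $\U$ to
polygonal paths with one fixed sequence of steps.

A null-homotopic loop of this kind can be contracted by finitely many moves. A move merges or
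splits parallel steps, which does not change $U_w$, or it exchanges two steps across a rectangle
in $\U$. To see this, cut the null-homotopy into pieces that lie in coordinate cubes. By
compactness, finitely many sequences of moves serve for all the relations.

Choose a small ball $B\subset\R^D$ about $0$. For clopen $A\subset Z$, write $B\times A$ for the
set of translates of points of $A$ by vectors in $B$. If $B$ is small enough, $B\times Z$ is a
disjoint union of boxes. Choose $B$ and $\U_0$ so that $\U_0$ contains the closures of all
translates by $B$ of all the paths and rectangles. Let $e_A$ be the projection given by
$\1_{B\times A}$.

Write $T\sim T'$ if $\lim_{t\downarrow0}\lim_\omega\|T-T'\|_{\HS}=0$. For
$f\in C_c^\infty(\U_0)$, we have
\[
\|f\xi-\xi f\|_{\HS}^2\le C\langle f\circ F_n,(1-P_t^n)(f\circ F_n)\rangle,
\]
so $f\xi\sim\xi f$ by \eqref{e:taylor}. By \eqref{e:dom}, this relation and those of
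Lemma~\ref{l:word} extend, with $\sim$, to the functions $\1_{B\times A}$. If $w$ leads from
$z\in A$ to $\theta(z)\in Z$, we obtain
\begin{equation}\label{e:ind}
e_A\xi\sim\xi e_A,\qquad U_we_A\xi\sim e_{\theta A}\xi\,U_w .
\end{equation}
If $w$ is one of the contractible loops, then also $U_we_A\xi\sim e_A\xi$.

Next we compute $\|e_A\xi\|_{\HS}$. Consider the measure
$f(F_n(x))^2p^n_t(x,x')\,d\mu_nd\mu_n$. By \eqref{e:poly} and the method of moments, the law of
$\bigl(u_n(x),(u_n(x')-u_n(x))/h\bigr)$ converges to $u_*(f^2\mu)\otimes N(0,2I)$. Moreover,
$h^Dq_t(y,y+hy')$ converges locally uniformly to $e^{-K|y|^2/2}$ times the density of $N(0,2I)$ at
$y'$. Hence $\|f\xi\|_{\HS}^2\to\int f^2e^{K|u|^2/2}d\mu$. Consequently
\begin{equation}\label{e:trace}
\lim_{t\downarrow0}\lim_\omega\|e_A\xi\|_{\HS}^2=c\,m(A),
\end{equation}
where $c>0$ does not depend on $A$.

For a piece $A$ of $A_s$, with steps $w$ and end point map $\theta$, put $v=e_{\theta A}U_we_A$.
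Its adjoint is the operator attached in the same way to the reversed path. By \eqref{e:ind},
\[
\xi v\sim e_{\theta A}\xi U_we_A\sim U_we_A\xi e_A\sim U_we_A\xi\sim v\xi .
\]
For clopen $A'\subset A$, we similarly have
$ve_{A'}\xi\sim e_{\theta A'}\xi U_w\sim e_{\theta A'}v\xi$. By induction, a product of such
operators along a concatenated path $w$ acts on $e_{A'}\xi$ as $U_w$ does, up to $\sim$. In
particular $v^*v\xi\sim e_A\xi$. For the product $v$ along a relation, $ve_C\xi\sim e_C\xi$. Let
$v_s$ be the sum of the operators $v$ over the pieces of $A_s$.

Only countably many statements are involved. So we can choose $t_k\to0$ and $n_k$ along which they
all hold as ordinary limits. The sequences $e_A$ and $v_s$ generate a separable $C^*$-algebra
$\mathcal A$ on $\bigoplus_ke_ZH_{n_k}$. For an operator $T$ on this space, with diagonal blocks
$T_k$, put
\[
\tau(T)=\lim_{k\to\omega}\frac{\langle T_ke_Z\xi,e_Z\xi\rangle_{\HS}}{\|e_Z\xi\|_{\HS}^2}.
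\]
Every $a\in\mathcal A$ asymptotically commutes with $e_Z\xi$. Moving $a$ to the right of $e_Z\xi$
and across the inner product gives $\tau(Ta)=\tau(aT)$. By Theorem~\ref{t:BO}, the GNS algebra is
embeddable. Two elements $a,a'$ agree in it whenever $a\xi\sim a'\xi$, because the trace vector is
separating. The relations above and \eqref{e:trace} give the assertions. \qed

\section{Convergence of generators}\label{s:gen}
We keep $Y$ and $X_n$ as in Section~\ref{s:mat}.

\subsection{Inverse limits and Brownian motion}
\begin{prop}\label{p:B}
\begin{enumerate}
\item Condition {\rm(I)} implies {\rm(B)}.
\item Let $(A_i^n)_i$ be finite Borel partitions of $Y$ whose mesh tends to zero in a metric for
its topology. Suppose that there are Borel partitions $(\tilde A_i^n)_i$ of $X_n$ with
\[
\sum_{i,j}\Bigl|\int_{\tilde A_i^n}P_t^n\1_{\tilde A_j^n}\,d\mu_n
-\int_{A_i^n}P_t\1_{A_j^n}\,d\mu\Bigr|\to0
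\]
for every rational $t>0$. Then some maps $F_n$ approximate the generator on $Y$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) A finite partition of an inverse limit is a limit in measure of partitions pulled back from
$X_n$. The lifted heat semigroups converge strongly \cite[Section~4]{SY}, and isomorphisms
intertwine heat semigroups \cite[Sections~6 and~7]{SY}.

(2) Let $F_n$ send $\tilde A_i^n$ to a point of $A_i^n$. For continuous $f$ and $k$,
\[
\langle f\circ F_n,P_t^n(k\circ F_n)\rangle\to\langle f,P_tk\rangle .
\]
This holds for rational $t$, and then for all $t>0$ by monotonicity and polarisation. Taking $k=1$
gives $(F_n)_*\mu_n\to\mu$. Laplace transformation gives the same convergence with
$(1-\Delta_n)^{-1}$ and $(1-\Delta_n)^{-2}$ in place of $P_t^n$. Now expand the square of the norm
in \eqref{e:gen}.
\end{proof}

\subsection{Weak convergence of pyramids}
Condition (W) is a statement about Lipschitz functions. It gives access to the generator through the
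bottom of the spectrum.

\begin{thm}\label{t:W}
Assume {\rm(W)}. Let $\varphi=(\varphi_1,\dots,\varphi_D)$, where each $\varphi_i$ is a finite linear
combination of eigenfunctions of $-\Delta$ on $Y$ with eigenvalues below the essential spectrum. Let
$\U$ be an open set on which $\varphi$ and its first two leafwise derivatives are continuous and
$d\varphi$ is invertible. Then some maps $F_n$ approximate the generator on $\U$.
\end{thm}

The following lemma expresses a gradient bound in terms of $1$-Lipschitz functions.

\begin{lem}\label{l:transfer}
Given $L\ge1$ and $\e>0$, there is a smooth function $\Psi:\R^k\to\R$ with the following property.
Let $X$ be a length mm-space or a weighted Riemannian lamination. Let $f:X\to[-L,L]$ and
$G:X\to[0,L]$ be continuous and $L$-Lipschitz, and suppose that the slope of $f$ is at most $G$. Then
there is a $k$-tuple $\mathbf f$ of Borel $1$-Lipschitz functions, bounded in terms of $L$ and $\e$,
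with
\[
\Psi(\mathbf f)=f,\qquad\sum_j|\partial_j\Psi|(\mathbf f)\le G+\e .
\]
\end{lem}
\begin{proof}
Take a finite smooth partition of unity $(\chi_c)$ near $[-L,L]\times[0,L]$. Choose it with supports
in closed rectangles $I_c\times J_c$, where $|I_c|\le\e^2/4L$, $|J_c|\le\e/2$ and $\max J_c\ge0$. Put
$a_c=\max J_c+\e/2$.

On the set $\{(f,G)\in I_c\times J_c\}$, the function $f$ is $a_c$-Lipschitz. For points at distance
less than $\e/2L$, integrate $G$ along almost minimising paths. For more distant points, use the bound
on $|I_c|$. Let $a_cf_c$ be the McShane extension of this restriction, truncated to $[-L,L]$. It is
Borel, being lower semicontinuous. Take
\[
\mathbf f=(f/L,G/L,(f_c)_c),\qquad\Psi(p,q,(r_c)_c)=\sum_c\chi_c(Lp,Lq)\,a_cr_c .
\]
We have $a_cf_c=f$ wherever $(f,G)\in\supp\chi_c$. So $\Psi(\mathbf f)=f$, and the derivatives in $p$
and $q$ vanish at $\mathbf f$. The other derivatives add up to $\sum_c\chi_ca_c\le G+\e$.
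\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:W}]
\emph{Step 1: the limit semigroup.}
Make a countable list of bounded Borel $1$-Lipschitz functions on $Y$. Include a uniformly dense set
of continuous ones with values in $[-1,1]$. Include also the tuples of Lemma~\ref{l:transfer} for all
$f$ in a $C^1$-dense countable set of smooth functions and all rational $\e$, with $G$ smooth and
$|\nabla f|\le G\le|\nabla f|+\e$.

By (W) and a diagonal argument, there are corresponding lists of $1$-Lipschitz functions on $X_n$,
each bounded uniformly in $n$, whose joint laws converge to the joint law on $Y$. The continuous
members of the list embed $Y$ in the Hilbert cube, and their counterparts map $X_n$ to the same cube.
Composing with a Borel nearest-point map defines $F_n:X_n\to Y$, and $(F_n)_*\mu_n\to\mu$.

The map $f\mapsto(f\circ F_n)_n$ on $C(Y)$ extends to an isometric embedding of $L^2(Y)$ in the
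Hilbert ultraproduct of the spaces $L^2(X_n)$. It respects composition with Lipschitz functions. Each
member of the list is represented by its counterparts.

Call a sequence \emph{tame} if its sup norms and Lipschitz constants are bounded. Let $\cH$ be the
closure of the classes of tame sequences. Every smooth function has a tame representative, so
$L^2(Y)\subset\cH$. By (F2), the $P_t^n$ induce a strongly continuous self-adjoint semigroup
$\cP_t=e^{t\cL}$ on $\cH$. Its form $\cE$ satisfies $\cE(k)\le\lim_\omega\Ch(k_n)$ for every
representative $(k_n)$ of $k$.

Let $f$ belong to the chosen set of smooth functions. Applying $\Psi$ to the counterparts of its tuple
gives a tame representative $(\tilde f_n)$ with
\begin{equation}\label{e:upper}
|\nabla\tilde f_n|\le|\nabla f|\circ F_n+2\e+o(1),
\end{equation}
where $o(1)\to0$ in $L^2$. By lower semicontinuity, $\cE\le\Ch$ on $W^{1,2}(Y)$.

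\smallskip
\emph{Step 2: the low eigenfunctions.}
Let $\lambda_0\le\lambda_1\le\cdots$ be the eigenvalues on $Y$ below the essential spectrum. Suppose that
$\cE\le\Lambda\|\cdot\|^2$ on a subspace of $\cH$ of dimension $j+1$. We claim that $\Lambda\ge\lambda_j$.

After an arbitrarily small increase of $\Lambda$, we may assume that the subspace has an orthonormal
basis with representatives $k_n^i$ obtained by applying $P^n_{r}$, for a fixed $r>0$, to tame sequences.
For a unit vector $c$, put $k^c_n=\sum_ic_ik_n^i$. The spectral theorem gives
$\lim_\omega\Ch(k^c_n)\le\Lambda$.

For $t>0$, the slope of $P^n_tk^c_n$ is at most
\[
G_n^c=\bigl(e^{-2K_nt}P^n_t\Gamma(k^c_n)+\e^2\bigr)^{1/2}.
\]
This is a tame sequence by (F3). Apply Lemma~\ref{l:transfer} to $(P_t^nk_n^c,G_n^c)$ for all $c$ in a
finite $\e$-net of the unit sphere. By (W), we can transfer these tuples, together with the functions
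$P^n_tk_n^i$, to $Y$ with almost the same joint law.

This gives functions $\hat k^i$ on $Y$ that are almost orthonormal. For each $c$ in the net, it also gives
a function close in $L^2$ to $\sum_ic_i\hat k^i$ whose Cheeger energy is at most $\Lambda$ plus a small
error. All errors tend to zero with $t$ and $\e$. Some unit combination of the $\hat k^i$ is orthogonal to
the first $j$ eigenfunctions. Using the nearest point of the net proves the claim.

We deduce that each of these eigenfunctions is an eigenvector of $-\cL$ with the same eigenvalue. Suppose
that this is known for the eigenvalues less than $\lambda$. By the claim, $\cE\ge\lambda\|\cdot\|^2$ on the
orthogonal complement of their eigenspaces in $\cH$. An eigenfunction with eigenvalue $\lambda$ lies in this
complement. It attains the bound, since $\cE\le\Ch$, and is therefore an eigenvector.

\smallskip
\emph{Step 3: their gradients.}
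For each member $\phi$ of a basis of these eigenfunctions, apply $e^{\lambda}P_1^n$ to a representative of
$\phi$, where $\lambda$ is its eigenvalue. Extend linearly. We obtain representatives $\tilde\phi_n$ such
that $\Delta_n\tilde\phi_n$ represents $\Delta\phi$. In particular $\lim_\omega\Ch(\tilde\phi_n)=\Ch(\phi)$.

For $\tilde f_n$ as in \eqref{e:upper}, integration by parts gives
\[
\lim_\omega\Ch(\tilde\phi_n-\tilde f_n)\le\Ch(\phi-f)+O(\e).
\]
Let $\e\to0$ and $f\to\phi$ in $W^{1,2}$. By \eqref{e:upper}, the class of $|\nabla\tilde\phi_n|$ is at most
$|\nabla\phi|$. The norms agree, so the two are equal. By polarisation,
$\Gamma(\tilde\varphi_{i,n},\tilde\varphi_{j,n})$ represents $\Gamma(\varphi_i,\varphi_j)$ in $L^1$. By the
chain rule, $\Delta_n(\Phi(\tilde\varphi_n))$ represents $\Delta(\Phi(\varphi))$ in $L^1$ for every
$\Phi\in C_c^\infty(\R^D)$.

\smallskip
\emph{Step 4: localisation.}
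We show that $\cL f=\Delta f$ for $f\in C_c^\infty(\U)$. By a partition of unity, we may take
$f=f_0(x)\1_A(z)$ in a box $B\times A$ on whose plaques $\varphi$ is a diffeomorphism. Choose
$\chi_0\in C_c^\infty(B)$, with values in $[0,1]$, equal to $1$ near $\supp f_0$.

Let $A'\subset A$ be a small clopen neighbourhood of a point $z_0$. Put
$\Phi=f_0\circ\varphi(\cdot,z_0)^{-1}$, extended by zero, and $\chi=\chi_0\1_{A'}$. Then
$k=\chi\,\Phi(\varphi)$ is close to $f_0\1_{A'}$ in the leafwise $C^2$ norm. Also, $\chi$ takes only the
values $0$ and $1$ on $\{\varphi\in\supp\Phi\}$.

Let $(\chi_n)$ be a tame representative of $\chi$. Let $\vartheta$ be a smooth function equal to $0$ near $0$
and to $1$ near $1$. Then $k_n=\vartheta(\chi_n)\Phi(\tilde\varphi_n)$ represents $k$. Moreover,
$\vartheta'(\chi_n)$ tends to zero in measure on $\{\tilde\varphi_n\in\supp\Phi\}$. For every tame sequence
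$(l_n)$, with class $l$, it follows that
\[
\lim_\omega\int\Gamma(k_n,l_n)\,d\mu_n
=-\lim_\omega\int\vartheta(\chi_n)\,l_n\,\Delta_n\bigl(\Phi(\tilde\varphi_n)\bigr)d\mu_n
=-\langle\Delta k,l\rangle .
\]
Replace $l_n$ by the tame sequence $\int_0^tP^n_rl_n\,dr$. This gives
$\cP_tk-k=\int_0^t\cP_r\Delta k\,dr$, that is, $\cL k=\Delta k$. Now sum over finer and finer clopen
partitions of $A$. Since $\cL$ is closed, $\cL f=\Delta f$. Thus $(1-\cL)^{-1}(f-\Delta f)=f$, which is
\eqref{e:gen}.
\end{proof}

\section{The example}\label{s:ex}
Fix the test and the constant $\eta$ of Lemma~\ref{l:test}.

\subsection{A lamination that realises the test}
Let $N_0$ be a connected sum of copies of $S^1\times S^3$ with $\pi_1(N_0)=\mathbb F$. The lamination
$(\widetilde N_0\times Z)/\mathbb F$ fibres over $N_0$, with fibre $Z$ over the base point. Represent the words
$r_j$ by disjoint embedded circles with tubular neighbourhoods $S^1\times B^3$. Represent the generators by
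loops that avoid these neighbourhoods.

Since $r_j$ fixes $C_j$, the part of the lamination over the $j$-th neighbourhood contains
$S^1\times B^3\times C_j$ as a clopen subset. Replace this subset by $B^2\times S^2\times C_j$, and call the
result $\Sigma$.

Each generator $s$ gives a continuous family of paths in $\Sigma$ from $z\in Z$ to $sz$. For $z\in C_j$, the
loop spelled by $r_j$ is null-homotopic in its leaf. Indeed, removing circles from a $4$-manifold does not
change its fundamental group. So the loop is freely homotopic to a circle that bounds a disc
$B^2\times\{\mathrm{pt}\}$. Fix these null-homotopies, locally independently of $z$.

A partition of unity gives a smooth leafwise immersion $\iota$ of $\Sigma$ into the unit sphere of some
$\R^D$, with $D\ge7$. Let $\mathcal N$ be its normal bundle in $\R^D$, and let $Y_0$ be the unit sphere bundle
of $\mathcal N\oplus\R$. This is a lamination of dimension $D$ that contains $\Sigma$ as a section.

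Identify a neighbourhood of $\Sigma$ in $Y_0$ with the vectors $\nu\in\mathcal N_p$ of length
$r=|\nu|\le3r_0$, and put $u(p,\nu)=\iota(p)+\nu$. For small $r_0$, the map $u$ is a local diffeomorphism on
leaves. Choose a smooth metric $g$ on $Y_0$ that equals the pull-back of the Euclidean metric on this tube.

Fix finitely many boxes that cover $\Sigma$ and whose plaques have closures in $\{r<r_0/4\}$. We call their
plaques the \emph{central plaques}. The chosen paths and null-homotopies are covered by chains of central
plaques. The chains have bounded length and depend locally constantly on $z$.

\subsection{Low eigenfunctions that give coordinates}
This step is needed only for (W).

\begin{lem}\label{l:res}
Let $\eta'>0$. One can modify $Y_0$ outside $\{r\le r_0\}$, and choose a smooth $V$ that vanishes on
$\{r\le r_0\}$, so that the following holds. There is a map $\varphi$ to $\R^D$ whose components are finite
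linear combinations of eigenfunctions below the essential spectrum. It satisfies $\|d\varphi-du\|\le1/2$ on
every central plaque outside a set of transverse measure less than $\eta'$.
\end{lem}
\begin{proof}
Let $\rho>0$ be small. Choose finitely many compact transversals $Z_j$ in the shell
$\{3r_0/2\le r\le5r_0/2\}$. We require their union to be $3\rho$-separated and $4\rho$-dense in the shell along
the leaves, and $u$ to take a constant value $y_j$ on $Z_j$. To find them, go through a finite $\rho$-dense
family of transversals. From each, keep the clopen set of points at distance at least $3\rho$ from those
already kept. Let $\Omega_j\cong B_\rho\times Z_j$ be the union of the leafwise $\rho$-balls about $Z_j$.

Let $H$ be the expected value of $y_j$, where $\Omega_j$ is the first of these sets hit by leafwise Brownian
motion. Then $H\in W^{1,2}$ equals $y_j$ on $\Omega_j$ and is harmonic off $\Omega=\bigcup_j\Omega_j$.

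Brownian motion started in the shell hits $\Omega$ before moving a distance $10\rho$ with probability at least
$c(D)>0$. Iterating this, $H-u\to0$ uniformly on $\{r=2r_0\}$ as $\rho\to0$. Since $u$ is harmonic in the tube,
the maximum principle gives the same on $\{r\le2r_0\}$. Fix $\rho$ so that $\|dH-du\|\le1/4$ on
$\{r\le r_0/2\}$.

Identify $Z_j$, as a measure space, with the Bernoulli shift of the free group on two generators, and refine.
Inside $B_{\rho/2}\times Z_j$ attach two $1$-handles whose holonomies are these two generators. Keep the name
$\Omega_j$ and the value $H=y_j$ there. Let $\beta$ be a smooth function that equals $1$ on the modified part
and vanishes outside $\Omega$. On the remaining annuli, let it be positive and radially non-increasing.

Write $\mu_0$ for the unweighted measure. If $\int_{\Omega_j}\beta f\,d\mu_0=0$ for every $j$, then
\begin{equation}\label{e:P1}
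\int\beta f^2d\mu_0\le C\int\beta|\nabla f|^2d\mu_0 .
\end{equation}
On the modified parts, this follows from the Poincar\'e inequality on plaques and the spectral gap of the
Bernoulli shift. It extends to the annuli by radial integration. Every point lies at bounded distance from
$\Omega$, so for all $f$ we also have
\begin{equation}\label{e:P2}
\int f^2d\mu_0\le C\int(\beta f^2+|\nabla f|^2)\,d\mu_0 .
\end{equation}

Put $e^{-V}=1+M\beta$, and use the unnormalised measure $\mu_M=(1+M\beta)\mu_0$, with Dirichlet form $E_M$. By
\eqref{e:P1} and \eqref{e:P2}, we have $E_M\ge c\|\cdot\|^2_{L^2(\mu_M)}$ on a subspace of finite codimension.
Here $c>0$ does not depend on $M$. So the essential spectrum lies in $[c,\infty)$.

Let $\varphi$ be the spectral projection of $H$ onto $[0,M^{-1/2}]$, and let $k=H-\varphi$. Since $E_M(H)=E_0(H)$
is independent of $M$,
\[
E_M(k)\le E_0(H),\qquad\int\beta|k|^2d\mu_0\le M^{-1/2}E_0(H).
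\]
By \eqref{e:P2}, $k$ is bounded in $W^{1,2}(\mu_0)$ as $M\to\infty$, and every weak limit vanishes on $\Omega$.
Because $H$ is harmonic off $\Omega$,
\[
E_M(k)=E_M(H,k)=E_0(H,k)\to0 .
\]
Thus $\varphi\to H$ in $W^{1,2}(\mu_0)$. Also $\Delta^l\varphi\to0$ in $L^2(\mu_M)$ for each $l\ge1$. By interior
elliptic estimates, the $C^1$ norm of $\varphi-H$ on a central plaque tends to zero in $L^2$ of the transverse
variable. Take $M$ large.
\end{proof}

\subsection{Making the curvature bound an equality}
Let $(Y_1,g,V)$ be the lamination of Lemma~\ref{l:res}. Choose $K<0$ so that
\[
\cR(g,V):=\Ric_g+\Hess_gV-Kg\ge g .
\]

\begin{lem}\label{l:glue}
One can modify $(g,V)$ in $\{r<r_0/2\}$ so that $\cR\ge0$ everywhere and a neighbourhood of $\Sigma$ is
$K$-Gaussian. Moreover, the conclusion of Lemma~\ref{l:res} can be kept, with $3/4$ in place of $1/2$ and $2\eta'$
in place of $\eta'$.
\end{lem}
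\begin{proof}
Put $V_0=K(|u|^2-1)/2$. Then $\Hess V_0=Kg$ on the tube. Since $|u|=1$ on $\Sigma$, we also have $V_0=O(r)$.
For small $\delta$, choose a cut-off $\chi(r)$ with values in $[0,1]$, equal to $1$ for $r\le\delta^2$ and to $0$
for $r\ge\delta$, such that
\[
r|\chi'|+r^2|\chi''|\le C/|\log\delta|.
\]
Let $W=V+\chi V_0$. Then $|\nabla W|$ is bounded independently of $\delta$. We have $\cR(g,W)=0$ for
$r\le\delta^2$ and $\cR(g,W)\ge g$ for $r\ge\delta$. In between,
\begin{equation}\label{e:loss}
\cR(g,W)\ge-\frac{C}{r|\log\delta|}\,g .
\end{equation}

We repair this by a time change. Write $\Delta_W=\Delta_g-\nabla W\cdot\nabla$. The conformal change formulas give
\begin{align*}
\cR\bigl(e^{2w}g,W+(D-2)w\bigr)=\cR(g,W)&-\bigl(\Delta_Ww+K(e^{2w}-1)\bigr)g\\
&-(D-2)\,dw\otimes dw-dw\otimes dW-dW\otimes dw .
\end{align*}
Let $w=-\vartheta(r)$, where $\vartheta$ is convex, vanishes near $0$ and satisfies $\vartheta'\le1$. Then
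$\vartheta\le r\vartheta'$ and $\Delta_gr=(D-5)/r+O(1)$. So the terms added to $\cR(g,W)$ are at least
\[
\Bigl(\vartheta''+\vartheta'\Bigl(\frac{D-5}{r}-C\Bigr)\Bigr)g\ge\frac{\vartheta'}{r}\,g
\qquad\text{for }r\le r_1 .
\]
Here $r_1<r_0/4$ is independent of $\delta$ and $\vartheta$.

Given a small $\alpha>0$, choose $\vartheta$ as follows. It vanishes on $[0,\delta^2/2]$, is convex on $[0,r_1]$,
and has derivative $\alpha$ on $[\delta^2,r_1]$. On $[r_1,\infty)$ it has $C^2$ norm $O(\alpha)$, and it vanishes
for $r\ge r_0/3$. For $r\ge r_1$, the added terms are $O(\alpha)$ and are absorbed by $\cR(g,W)\ge g$. Now take
$\delta<r_1$ with $C/|\log\delta|\le\alpha$. Then the gain $\alpha/r$ compensates for \eqref{e:loss}. So $\cR\ge0$
everywhere, and $\{r<\delta^2/2\}$ is $K$-Gaussian.

As $\alpha,\delta\to0$, the functions $w$ and $\chi V_0$ tend uniformly to zero. The ratios of the new $L^2$ norms
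and Dirichlet forms to the old ones therefore tend uniformly to $1$. So the bottom of the essential spectrum
converges, and the spectral projections for isolated eigenvalues converge in $W^{1,2}$. We obtain maps $\varphi'$ of
the required kind with $\varphi'\to\varphi$ in $W^{1,2}$.

The new generator is $e^{-2w}\Delta_W$. Near the central plaques, its eigenfunctions satisfy
$\Delta_g\phi=\nabla W\cdot\nabla\phi-\lambda e^{2w}\phi$, with uniformly bounded coefficients. Elliptic estimates
bound the $C^{1,1/2}$ norms of $\varphi'$ on central plaques in $L^2$ of the transverse variable. By interpolation,
the $C^1$ norms of $\varphi'-\varphi$ tend to zero in the same sense. This proves the last assertion.
\end{proof}

\subsection{Proof of Theorems~\ref{t:main} and~\ref{t:finite}}
Let $Y$ be the lamination of Lemma~\ref{l:glue}, for a small $\eta'$ to be chosen. It satisfies $\RCD(K,\infty)$
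by Proposition~\ref{p:rcd}.

Call a central plaque \emph{good} if $\|d\varphi-du\|\le3/4$ on it. By Lusin's theorem, we may discard a further
transverse measure $\eta'$ and assume that $\varphi$, as a $C^2$ function on a good plaque, depends continuously on
the plaque. After a refinement, the good plaques form clopen subsets of the transversals. Let $\U$ be the
intersection of their union with the $K$-Gaussian neighbourhood of $\Sigma$. It is open and $K$-Gaussian, and it
satisfies the hypotheses of Theorem~\ref{t:W}.

We claim that no maps from $\RCD(K_n,\infty)$ mm-spaces with $K_n\to K$ approximate the generator on $\U$.

Let $Z_0$ be the set of points of $Z$ that lie in a good plaque. Let $A_s\subset Z_0$ be the set of $z$ for which
the chain covering the path from $z$ to $sz$ is good. Let $Z'$ be the set of $z\in\bigcap_sA_s$ with the following
property: whenever $z\in C_j$, all chains used by the loop $r_j$ at $z$ and by its null-homotopy are good. These
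sets are clopen. The chains have bounded length and holonomy preserves $m$, so $m(Z')\ge1-C\eta'$. The constant $C$
was determined before $\eta'$. Choose $\eta'$ with $C\eta'\le\eta$.

If such maps existed, we could apply Theorem~\ref{t:matrix} to $Z_0$, the paths over the sets $A_s$, and the
relations $(r_j,C_j\cap Z')$. Take the direct sum of the resulting algebra with $L^\infty(Z\setminus Z_0)$, with the
trace extending $m$. It is still embeddable. In a finite von Neumann algebra every partial isometry extends to a
unitary. Extending the $v_s$ gives a model over $Z'$. This contradicts Lemma~\ref{l:test} and proves the claim.

Suppose that for every $\e>0$ some sequence of $\RCD(K-\e,\infty)$ mm-spaces satisfied (W). A diagonal sequence
would satisfy (W) with $K_n\to K$. Theorem~\ref{t:W} would then contradict the claim. So (W) is excluded for some
$\e>0$.

Next, take finite Borel partitions of $Y$ whose mesh tends to zero, the $n$-th having $l_n$ elements. Enumerate the
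positive rationals. Suppose that for every $n$ the inequality of Theorem~\ref{t:finite} failed for some
$\RCD(K-1/n,\infty)$ mm-space, with the $n$-th partition, the first $n$ rational times, and the right side
$1/(nl_n^2)$. Then Proposition~\ref{p:B}(2) would contradict the claim. So the inequality holds for some partition,
some finite set of times and some $\e>0$, for all $\RCD(K-\e,\infty)$ mm-spaces. This excludes (B), and by
Proposition~\ref{p:B}(1) it excludes (I).

Finally, let $\e$ serve in both conclusions. Since $|dV|$ is bounded, for large $N$ we have
\[
\Ric+\Hess V-\frac{dV\otimes dV}{N-D}\ge(K-\e/2)\,g .
\]
Rescale the metric so that $K-\e/2$ becomes $-1$, rescale the times accordingly, and decrease $\e$. This proves both
theorems. \qed

\end{document}
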